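\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}
\newcommand{\opn}{\operatorname}
\newcommand{\mrm}{\mathrm}
\newcommand{\mcal}{\mathcal}
\newcommand{\mfrak}{\mathfrak}
\newcommand{\mbb}{\mathbb}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bdot}{{\textstyle\cdot}}
\renewcommand{\paragraph}[1]{\bigskip\noindent\textbf{#1.}}

\title{Local Vanishing of Algebraic Chern-Simons Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An integrable connection with matrix $\theta$ over a function field $K$ has Chern-Simons forms $\tr\theta^{2m-1}$, $m\geq 2$. Bloch and Esnault asked whether these closed forms are always exact. We prove that they are exact:
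(1) when $K$ has characteristic $p$;
(2) in characteristic $0$, over the completion of $K$ at every $p$-adic place; and
(3) on any smooth affine model, modulo every integer whose prime factors exceed the rank.
Nothing is assumed about singularities, monodromy or $p$-curvature. Exactness over $K$ itself remains open in characteristic $0$. We prove it for flat bundles on projective varieties when $m$ is large compared with the Hodge numbers.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a smooth variety over a field $k$, with function field $K$, and let $(\mcal{E},\nabla)$ be a vector bundle of rank $r$ with an integrable connection. A frame of $\mcal{E}$ at the generic point gives a matrix $\theta\in\mrm{M}_r(\Omega^1_{K/k})$ with $\dd\theta=\theta\wedge\theta$. For $m\geq2$ the form
\[ T_m(\theta):=\tr(\theta^{2m-1}) \]
is closed, and its class $w_m(\mcal{E},\nabla)\in\mrm{H}^{2m-1}_{\mrm{DR}}(K/k)$ is independent of the frame. In characteristic $0$ this is, up to a nonzero rational factor, the {\em algebraic Chern-Simons class} of Bloch and Esnault \cite{BE1}. Their Basic Question 0.3.1 asks whether it is always zero. H\"ubl and Yekutieli \cite{HY} raised the same question for integrable adelic connections. The two questions turn out to be equivalent (Proposition \ref{adelic}).

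The question is about algebraic cycles. If $X$ is a complex projective variety, then $w_m(\mcal{E},\nabla)=0$ exactly when a nonzero multiple of the Chern class $c_m(\mcal{E})$ is homologous to zero on a divisor (\cite{BE1} Theorem 5.6.2). For $m=2$ this says that $c_2(\mcal{E})$ is torsion in the Griffiths group.

Most general results concern coarser invariants. Reznikov \cite{Re} proved that the Deligne Chern classes $c_m$, $m\geq2$, of a flat bundle on a projective variety are torsion, and Iyer-Simpson \cite{IS} recently extended this to canonical extensions. Esnault showed that $w_m$ has no residues, even along irregular singularities (\cite{Es} Theorem 2.4). On the level of cycles there are results for Gauss-Manin connections, which come from Riemann-Roch (\cite{BE2}, \cite{EV}). For flat automorphic bundles see \cite{EH}.

In this paper we answer the question affirmatively at all $p$-adic places of $K$, for every integrable connection. We do not settle it over $K$. What is left is a Hasse principle for exact forms, which is stated as Question \ref{hasse}.

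The method starts from the observation that an elementary change of frame alters $T_m(\theta)$ by the differential of an explicit form with no denominators. Over a nonarchimedean field, Gaussian elimination breaks any change of frame into elementary steps whose derivatives are no larger than the two connection matrices. Hence a sequence of frames with $\theta\to0$ produces a convergent series for a primitive of $T_m(\theta)$. Such frames exist only for special connections. However $w_m$ depends only on the adjoint group of the identity component of the differential Galois group, and we show that the representations of this adjoint group always have such frames.

Here are the main results.

\paragraph{Positive Characteristic}
Suppose $\opn{char}k=p>0$. Theorem \ref{thmA} says that there is a frame at the generic point in which $T_m(\theta)=0$ for all $m\geq2$. Consequently $T_m(\theta)$ is exact for every frame on every affine open set of $X$. There is no restriction on $p$ or on the rank, and the $p$-curvature need not be nilpotent.

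\paragraph{The $p$-adic Places}
Suppose $\opn{char}k=0$. By a {\em $p$-adic place} of $K/k$ we mean a discrete valuation $v$ of $K$, of residue characteristic $p$, such that the extension of residue fields has the same transcendence degree as $K/k$. If $k$ is a number field, each component of each closed fiber of a normal model of $X$ gives such a place. In Theorem \ref{thmB} we prove that for every $p$-adic place $v$
\[ T_m(\theta)=\dd\beta,\qquad \beta\in K_v\otimes_K\Omega^{2m-2}_{K/k}, \]
where $K_v$ is the completion. Small primes are included, and so are places where $X$ or $\nabla$ has bad reduction. If the place is smooth and $p>r$, the primitive can be chosen with
\[ |\beta|\leq|\theta|^{2m-2}. \]
Note that $T_m(\theta)$ is exact, and not merely a limit of exact forms. The two notions differ in $p$-adic De Rham cohomology; cf.\ \cite{CDA}.

\paragraph{Divisibility}
The bound on $\beta$ has a purely algebraic consequence. Let $B$ be a smooth $\mbb{Z}$-algebra, $R$ a smooth $B$-algebra, and $\theta$ an integrable matrix with entries in $\Omega^1_{R/B}$. Every integrable matrix over a function field of characteristic $0$ comes from such a model. By Theorem \ref{thmC} the class
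\[ [T_m(\theta)]\in\mrm{H}^{2m-1}(\Omega^{\bdot}_{R/B}) \]
is divisible by every integer prime to $r!$, and a nonzero multiple of it is divisible by all positive integers.

\paragraph{Variations of Hodge Structure}
Our one result over $K$ itself in characteristic $0$ is independent of the others. Let $X$ be a complex projective variety. By a theorem of Simpson, $(\mcal{E},\nabla)$ deforms to a complex variation of Hodge structure, say with Hodge numbers $h^a$. Theorem \ref{thmD} says that
\[ w_m(\mcal{E},\nabla)=0\quad\text{for}\quad m>\max\nolimits_a\,(h^a+h^{a+1}). \]

\paragraph{Related Work}
The closest precedent for the local approach is Esnault's proof that $w_m$ is unramified, which applies Levelt's decomposition along a divisor of a compactification. Primary Chern classes of crystals were shown to vanish by Esnault-Shiho \cite{ES} and Bhatt \cite{Bh}.

Several of our tools are known. Section 2 rests on the Azumaya property of differential operators (cf.\ \cite{BMR}), of which we reprove the piece we need. Frobenius antecedents are due to Christol-Dwork \cite{CD}. Part 1 of Proposition \ref{spectral} is a form of the decomposition by refined radii of Xiao \cite{Xi}, and Kedlaya \cite{Ke} used such decompositions to study Tannakian groups. The identity of Chern forms in Section 6 goes back to Griffiths; cf.\ \cite{CGG}.

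\section{Chern-Simons Forms of Integrable Connections}

In this section $K$ is a field of any characteristic, and $\Omega^{\bdot}$ is a differential graded algebra which is the exterior algebra of a finite dimensional $K$-vector space $\Omega^1$. A {\em module} will mean a finite dimensional $K$-vector space $M$ with an integrable connection. A matrix is {\em constant} if it is killed by $\dd$. Throughout the paper $m\geq2$.

Frames are columns, and the matrix of a frame $\boldsymbol{e}$ is defined by $\nabla\boldsymbol{e}=\theta\boldsymbol{e}$. Integrability reads $\dd\theta=\theta^2$. The matrix of the frame $g\boldsymbol{e}$ is
\begin{equation}\label{gauge}
\theta^g=\dd g\cdot g^{-1}+g\theta g^{-1}=g(\theta+g^{-1}\dd g)g^{-1},
\end{equation}
so that $(\theta^g)^h=\theta^{hg}$. For $j\geq1$ one has
\begin{equation}\label{powers}
\dd(\theta^{2j-1})=\theta^{2j},\qquad \tr(\theta^{2j})=0 .
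\end{equation}
The first formula follows from $\dd(\theta^2)=0$. For the second, a cyclic permutation shows that the trace equals its own negative. This suffices in any characteristic, since the identity can be checked in a free exterior algebra over $\mbb{Z}$. In particular $T_m(\theta)$ is closed.

Let $E_{ij}$ be the matrix units. We call $g$ {\em elementary} if $g=1+fE_{ij}$ with $i\neq j$, or $g=1+(u-1)E_{ii}$ with $u\neq0$. In both cases $g^{-1}\dd g=\omega E$, where $E$ is a matrix unit and $\omega$ is the closed form $\dd f$ or $\dd u/u$.

\begin{lem}\label{elementary}
If $\theta$ is integrable and $g$ is elementary, then
\[ T_m(\theta^g)-T_m(\theta)=-(2m-1)\,\dd\bigl(\omega\wedge\tr(E\theta^{2m-3})\bigr). \]
If $g$ is constant then $T_m(\theta^g)=T_m(\theta)$.
\end{lem}

\begin{proof}
By (\ref{gauge}), $T_m(\theta^g)=\tr(\theta+g^{-1}\dd g)^{2m-1}$. This proves the last assertion. In the elementary case $\omega\wedge\omega=0$, and a cyclic permutation of an odd number of factors has sign $+1$. Therefore
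\begin{equation}\label{expand}
\tr(\theta+\omega E)^{2m-1}=T_m(\theta)+(2m-1)\,\omega\wedge\tr(E\theta^{2m-2}).
\end{equation}
Now use (\ref{powers}) and $\dd\omega=0$.
\end{proof}

Since elementary matrices generate $\mrm{GL}_r(K)$, the class $w_m(M):=[T_m(\theta)]$ in $\mrm{H}^{2m-1}(\Omega^{\bdot})$ depends only on $M$.

\begin{prop}\label{formal}
\begin{enumerate}
\item If $\theta$ is block triangular, $T_m(\theta)$ is the sum of the forms of the diagonal blocks. So $w_m$ is additive in exact sequences.
\item $T_m(\theta+\omega\cdot1)=T_m(\theta)$ for any $1$-form $\omega$. So $w_m$ vanishes in rank $1$.
\item $w_m(M\otimes M')=\opn{rank}(M')\,w_m(M)+\opn{rank}(M)\,w_m(M')$.
\item If $\opn{char}K=0$ and $w_m(M)$ vanishes over a finite extension of $K$, then $w_m(M)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Part 1 is clear, and part 2 is (\ref{expand}) with $E=1$.

3.\ The matrices $a=\theta\otimes1$ and $b=1\otimes\theta'$ anticommute, so $(a+b)^{2m-1}=(a+b)(a^2+b^2)^{m-1}$. By (\ref{powers}) only $a^{2m-1}$ and $b^{2m-1}$ contribute to the trace.

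4.\ The trace map of the extension commutes with $\dd$.
\end{proof}

Next we compare $w_m$ with the adelic classes. Let $X$ be a smooth variety over a field $k$ of characteristic $0$, with generic point $\eta$. Let $P$ be an invariant polynomial of degree $m$. To an integrable adelic connection $\nabla$ on $\mcal{E}$, Section 4 of \cite{HY} attaches a class $\mrm{T}P(\mcal{E};\nabla)\in\Gamma(X,\mcal{H}^{2m-1}_{\mrm{DR}})$. By \cite{BO} this group is contained in $\mrm{H}^{2m-1}_{\mrm{DR}}(K/k)$.

\begin{prop}\label{adelic}
The component $\nabla_{(\eta)}$ of $\nabla$ at the chain $(\eta)$ is an integrable connection on $\mcal{E}_\eta$, and
\[ \mrm{T}P(\mcal{E};\nabla)=a_P\cdot w_m(\mcal{E}_\eta,\nabla_{(\eta)}). \]
Here $a_P\in k$ depends only on $P$, and it is nonzero for $P(x)=\tr x^m$.
\end{prop}

\begin{proof}
Taking the component at $(\eta)$ is a homomorphism of differential graded algebras from the Thom-Sullivan adeles to $\Omega^{\bdot}_{K/k}$. It is compatible with integration on the fiber, and on the generic stalk it is left inverse to the quasi-isomorphism from $\Omega^{\bdot}_{X/k}$. So $\mrm{T}P(\mcal{E};\nabla)$ is represented by the transgression form $\mrm{T}P(\theta)$ of a matrix $\theta$ of $\nabla_{(\eta)}$.

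The curvature of $s\theta$ is $(s-s^2)\theta^2$. Hence $\mrm{T}P(\theta)$ is a nonzero rational multiple of $\tilde P(\theta,\theta^2,\ldots,\theta^2)$, where $\tilde P$ is the polarization. Write $P$ as a polynomial in the functions $\tr x^j$. By (\ref{powers}) only the term in $\tr x^m$ survives.
\end{proof}

An algebraic connection induces an adelic one. So the questions of \cite{BE1} and \cite{HY} are equivalent, and the local results below apply to both.

\section{Positive Characteristic}

\begin{thm}\label{thmA}
Let $X$ be a smooth variety over a field $k$ of characteristic $p>0$, and let $(\mcal{E},\nabla)$ be a vector bundle with an integrable connection.
\begin{enumerate}
\item There is a frame at the generic point whose matrix is block triangular, with diagonal blocks $\theta_a$ satisfying $\theta_a\wedge\theta_a=0$.
\item If $\theta$ is the matrix of any frame on an affine open set $U$, then $T_m(\theta)$ is exact on $U$.
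\end{enumerate}
\end{thm}

\begin{proof}
1.\ We may assume that the generic fiber $M$ is irreducible. Choose a separating transcendence basis $t_1,\ldots,t_n$ of $K/k$. Let $\partial_i$ be the dual derivations, $\nabla_i:=\nabla(\partial_i)$ and $K':=kK^p$.

The horizontal endomorphisms of $M$ form a division algebra $\Delta$, finite over $K'$. Since $\partial_i^p=0$, the operator $\nabla_i^p$ is $K$-linear, and it lies in the center of $\Delta$. Choose a maximal subfield $L\subset\Delta$. It contains the center and is its own centralizer. Then $M$ is a module over
\[ A:=K\otimes_{K'}L\cong L[x_1,\ldots,x_n]/(x_1^p-t_1^p,\ldots,x_n^p-t_n^p), \]
a local artinian complete intersection of dimension $p^n$ over $L$. We claim that $M\cong A$.

Let $\mcal{D}\subset\opn{End}_L(M)$ be the algebra generated by $A$ and the $\nabla_i$. The $\mcal{D}$-module $M$ is simple with commutant $L$, so $\mcal{D}=\opn{End}_L(M)$. On the other hand $\mcal{D}$ is spanned over $A$ by the $p^n$ monomials in the $\nabla_i$ with exponents less than $p$. Therefore $\dim_LM\leq p^n$.

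The annihilator of $M$ in $A$ is stable under the $\partial_i$. It must be zero, because any nonzero element of $A$ has an iterated derivative in $L^\times$. So some $x\in M$ is not killed by the socle of $A$. The socle is the unique minimal ideal, hence $Ax\cong A$, and $M=Ax$ by dimension.

Write $\nabla_ix=a_ix$ with $a_i\in A$, and let $(b_j)$ be a basis of $L$ over $K'$. Then $(b_jx)$ is a frame of $M$. Its matrix is $\theta=\sum\theta_i\,\dd t_i$, where $\theta_i$ is the matrix of multiplication by $a_i$ on $A$. The $\theta_i$ commute, so $\theta\wedge\theta=0$.

\medskip\noindent
2.\ By part 1 and Lemma \ref{elementary}, $T_m(\theta)$ is exact at the generic point. Let $U'$ be the Frobenius twist of $U$. The Cartier isomorphism (\cite{Ka} Theorem 7.2) identifies $\mrm{H}^{2m-1}_{\mrm{DR}}(U)$ with $\Gamma(U',\Omega^{2m-1}_{U'/k})$, and this module injects into its generic fiber.
\end{proof}

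\section{Modules over $p$-adic Function Fields}

Let $C$ be a complete, algebraically closed, nonarchimedean field of characteristic $0$ and residue characteristic $p$. The {\em Gauss field} in the variables $t_1,\ldots,t_n$ is the completion of $C(t_1,\ldots,t_n)$ for the Gauss norm.

\begin{dfn}
A {\em $p$-adic function field} is a finite extension $F$ of a Gauss field $F_0$. If $F/F_0$ is unramified, we call $t_1,\ldots,t_n$ {\em coordinates} of $F$.
\end{dfn}

We write $\mcal{O}$ for the valuation ring of $F$ and $\tilde F$ for the residue field. Note that $|F^\times|=|C^\times|$. The derivations $\partial_i=\partial/\partial t_i$ extend continuously to $F$. They define a De Rham complex $\Omega^{\bdot}_F$, which is the exterior algebra on the $\dd t_i$.

According to Lemma \ref{fields}, every $p$-adic function field has coordinates, and its field of constants is $C$. For the rest of this section we fix coordinates. Then $|\partial_i^j/j!|\leq1$ for all $j$ (\cite{KX} Lemma 1.4.5). The norm of a form, or of a matrix of forms, is the largest absolute value of a coefficient with respect to the $\dd t_i$.

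Set $\rho_0:=|p|^{1/(p-1)}$. Given a module $M$ over $F$ let $\nabla_i:=\nabla(\partial_i)$ and
\[ R_i(M):=\rho_0/|\nabla_i|_{\mrm{sp}}\in(0,1], \]
where $|\cdot|_{\mrm{sp}}$ is the spectral norm. This is the radius of convergence of the Taylor series $\sum_jz^j\nabla_i^j/j!$. It is unchanged by unramified extensions. For any $\rho$, the modules with $R_i\geq\rho$ are closed under subquotients, direct sums, duals and tensor products (\cite{KX} Remark 1.2.7 and Lemma 1.2.9). We say $M$ is {\em convergent} if $R_i(M)=1$ for all $i$.

\begin{lem}[Frobenius Antecedent]\label{antecedent}
Fix $i$. There is a $p$-adic function field $F'\subset F$ with coordinates $t_1,\ldots,t_i^p,\ldots,t_n$, such that $\tilde F/\tilde F'$ is purely inseparable and the following holds. Every module $M$ with $R_i(M)>\rho_0$ is canonically of the form $F\otimes_{F'}M'$, where
\[ R_i(M')=R_i(M)^p\quad\text{and}\quad R_j(M')=R_j(M)\ \text{ for }j\neq i. \]
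The construction $M\mapsto M'$ commutes with tensor operations.
\end{lem}

This is due to Christol and Dwork; cf.\ \cite{CD} and \cite{KX} \S1.4. A proof in our setting is given in Appendix A.

\begin{lem}\label{small}
A convergent module has frames whose matrices have arbitrarily small norm.
\end{lem}

\begin{proof}
First we find a frame with $|\theta|\leq1$. Take any frame $(e_j)$. The $\nabla_i$ commute and have spectral norm $\rho_0<1$, so $\nabla^Ie_j\to0$ as the multi-index $I$ tends to infinity. Thus the $\mcal{O}$-module generated by all the $\nabla^Ie_j$ is finitely generated, hence free. It is stable under the $\nabla_i$, and any basis of it will do.

Now let $q=p^e$. Applying Lemma \ref{antecedent} $e$ times in each variable, we descend $M$ to a convergent module over a field with coordinates $t_1^q,\ldots,t_n^q$. So $M$ has a frame with matrix $\sum\theta_i\,\dd(t_i^q)$, $|\theta_i|\leq1$. Its norm over $F$ is at most $|q|$.
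\end{proof}

The next proposition is what allows us to treat modules that are not convergent.

\begin{prop}\label{spectral}
Let $M$ be a module of rank $r$ which stays irreducible over every unramified extension of degree dividing $r!$. Suppose $R_i(M)<1$. Then:
\begin{enumerate}
\item $R_i(\opn{End}M)>R_i(M)$.
\item If $p\nmid r$ then $R_i(\det M)=R_i(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $R_i(M)>\rho_0$ we may replace $M$ by its antecedent $M'$. Indeed, the three radii in question are all raised to the power $p$. The hypothesis passes to $M'$, since an unramified extension of $F'$ gives an unramified extension of $F$ of the same degree. After finitely many steps $R_i(M)\leq\rho_0$, that is $|\nabla_i|_{\mrm{sp}}\geq1$.

Choose a cyclic vector $x$ for $\nabla_i$, and write $\nabla_i^rx=\sum_{j<r}a_j\nabla_i^jx$. The theorem of Christol-Dwork (\cite{KX} Proposition 1.3.2) says that
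\[ \max(1,|\nabla_i|_{\mrm{sp}})=\max\nolimits_j\,(1,|a_j|^{1/(r-j)}). \]
Hence there is $\lambda\in C$ with $|\lambda|\leq1$ such that $D:=\lambda\nabla_i$ has spectral norm $1$. Moreover $D$ preserves the $\mcal{O}$-lattice $L$ with basis $x,Dx,\ldots,D^{r-1}x$.

Consider any finite free $\mcal{O}$-module $V$ with an operator $D$ satisfying the Leibniz rule for $\lambda\partial_i$. Since $\partial_i^p\mcal{O}\subset p\mcal{O}$, the operator $D^p$ is $\mcal{O}$-linear on $V/pV$. Let $\psi_V$ be its reduction, a linear endomorphism of $\tilde V:=\tilde F\otimes V$. We shall use three facts.
\begin{enumerate}
\item[(i)] $\psi_V$ is nilpotent if and only if $|D|_{\mrm{sp}}<1$. Indeed, if it is nilpotent, then by linearity modulo $p$ a power of $D$ maps $V$ into $cV$ with $|c|<1$. The converse is clear.
\item[(ii)] If $\psi_V$ is invertible then $D$ is a bijective isometry of $V$. Indeed, $D^p$ is bijective on $V/pV$, and $V$ is $p$-adically complete.
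\item[(iii)] On $\opn{Hom}(V,W)$ the operator $\psi$ is $X\mapsto\psi_WX-X\psi_V$, and on $\det V$ it is $\tr\psi_V$. This is the Leibniz rule for $p$-th powers in characteristic $p$.
\end{enumerate}

By (i), $\psi:=\psi_L$ is not nilpotent. We claim that it has only one eigenvalue in an algebraic closure of $\tilde F$. Suppose not. After an unramified extension of degree dividing $r!$, all eigenvalues are purely inseparable over $\tilde F$. Then some idempotent of $\tilde F[\psi]$ splits $\tilde L=\tilde L_1\oplus\tilde L_2$ into nonzero pieces with no common eigenvalue. The commutator with $D$ is a derivation of the commutative ring $\tilde F[\psi]$, so it kills this idempotent. Thus $D$ preserves both pieces.

Lift the splitting to $L=L_1\oplus L_2$, and write
\[ D(x_1+x_2)=(D_1x_1+Bx_2)+(B'x_1+D_2x_2). \]
Here $B$ and $B'$ are $\mcal{O}$-linear of norm less than $1$. The graph of $X\in\opn{Hom}(L_1,L_2)$ is stable under $D$ if and only if
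\[ D_2X-XD_1=XBX-B'. \]
By (ii) and (iii) the left side is a bijective isometry in $X$. So the contraction principle gives a solution with $|X|<1$.

Let $M_1\subset M$ be the span of the graph. The lattices induced by $L$ in $M_1$ and $M/M_1$ reduce to $\tilde L_1$ and $\tilde L_2$. By (ii) and (iii) again, no nonzero $F$-linear map $M_1\to M/M_1$ commutes with $D$. But each $\nabla_j$ induces such a map. So $M_1$ is stable under all the $\nabla_j$, contradicting irreducibility.

Thus $\psi$ has a single eigenvalue $\alpha\neq0$. By (iii), $\psi$ is nilpotent on $\opn{End}\tilde L$, and it is $r\alpha$ on $\det\tilde L$. Both assertions now follow from (i).
\end{proof}

\section{Vanishing at the $p$-adic Places}

Let $K/k$ be a finitely generated extension in characteristic $0$, of transcendence degree $n$, and let $v$ be a $p$-adic place. Choose units $t_1,\ldots,t_n\in K$ whose residues are algebraically independent over the residue field of $k$. Then $v$ induces the Gauss norm on $k(t_1,\ldots,t_n)$, and $K_v$ is finite over the completion $K_0$ of this field. We call $v$ {\em smooth} if the $t_i$ can be chosen with $K_v/K_0$ unramified. In that case we use these $\dd t_i$ to define the norm of a form.

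\begin{thm}\label{thmB}
Let $v$ be a $p$-adic place of $K/k$, and let $\theta$ be an integrable $r\times r$ matrix with entries in $K_v\otimes_K\Omega^1_{K/k}$.
\begin{enumerate}
\item There is a form $\beta\in K_v\otimes_K\Omega^{2m-2}_{K/k}$ with $T_m(\theta)=\dd\beta$.
\item If $v$ is smooth and $p>r$, then $\beta$ can be chosen with $|\beta|\leq|\theta|^{2m-2}$.
\end{enumerate}
The same assertions hold over any $p$-adic function field, with the norm given by coordinates.
\end{thm}

We need three preparatory results. In all of them $F$ is a $p$-adic function field with coordinates.

\begin{prop}\label{frames}
Let $\theta$ and $\theta'$ be the matrices of two frames of a module over $F$. If $|\theta|,|\theta'|\leq\epsilon$, then
\[ T_m(\theta')-T_m(\theta)=\dd\beta\quad\text{with}\quad|\beta|\leq\epsilon^{2m-2}. \]
\end{prop}

The point is that the bound does not involve the transition matrix.

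\begin{proof}
Call an elementary matrix {\em admissible} if it lies in $\mrm{GL}_r(\mcal{O})$ and its form $\omega$ has $|\omega|\leq\epsilon$. An admissible change of frame preserves the inequality $|\theta|\leq\epsilon$. By Lemma \ref{elementary} it changes $T_m(\theta)$ by a form $\dd\beta$ with $|\beta|\leq\epsilon^{2m-2}$.

Write $\theta'=\theta^g$, so that $\dd g=\theta'g-g\theta$. The same equation for the exterior powers of the module gives
\begin{equation}\label{minors}
|\dd(\wedge^jg)|\leq\epsilon\,|{\wedge^jg}|,\qquad 1\leq j\leq r.
\end{equation}
Perform Gaussian elimination on $g$, at each step taking as pivot an entry of largest absolute value. After reordering the two frames we get
\[ g=U_-\cdot\opn{diag}(a_1,\ldots,a_r)\cdot U_+,\qquad|a_1|\geq\cdots\geq|a_r|, \]
where $U_-,U_+\in\mrm{GL}_r(\mcal{O})$ are lower and upper unipotent. The leading principal minor $\Delta_j=a_1\cdots a_j$ of $g$ then satisfies $|\Delta_j|=|{\wedge^jg}|$. So (\ref{minors}) gives $|\dd\Delta_j/\Delta_j|\leq\epsilon$, and hence $|\dd a_j/a_j|\leq\epsilon$.

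Each entry $f$ of $U_\pm$ is, for some $j$, a $j\times j$ minor of $g$ divided by $\Delta_j$. So (\ref{minors}) also gives $|\dd f|\leq\epsilon$. A unipotent triangular matrix is the product, in a suitable order, of the matrices $1+fE_{ij}$ formed from its entries. Therefore $U_+$ and $U_-^{-1}$ are products of admissible matrices. Replacing $\theta$ by $\theta^{U_+}$ and $\theta'$ by $(\theta')^{U_-^{-1}}$, we may assume $g$ is diagonal.

Since $|F^\times|=|C^\times|$ we can write $g=cu$, where $c$ is a constant diagonal matrix and $u$ is a diagonal matrix of units. Then $u$ is a product of admissible matrices, and $T_m(\theta')=T_m(\theta^u)$.
\end{proof}

\begin{lem}\label{convergent}
If $\theta$ is a matrix of a convergent module, then $T_m(\theta)=\dd\beta$ with $|\beta|\leq|\theta|^{2m-2}$.
\end{lem}

\begin{proof}
We may assume $\theta\neq0$. By Lemma \ref{small} there are frames with matrices $\theta_0=\theta,\theta_1,\theta_2,\ldots$ such that $|\theta_e|\leq2^{-e}|\theta|$. By Proposition \ref{frames},
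\[ T_m(\theta_e)-T_m(\theta_{e+1})=\dd\beta_e,\qquad|\beta_e|\leq(2^{-e}|\theta|)^{2m-2}. \]
As $m\geq2$, the series $\beta=\sum\beta_e$ converges. Since $\dd$ is continuous and $T_m(\theta_e)\to0$, we get $\dd\beta=T_m(\theta)$.
\end{proof}

\begin{lem}\label{submodule}
Suppose $M$ has a frame with $|\theta|\leq\epsilon$, and $M_1\subset M$ is a submodule. Then $M$ has a frame which begins with a frame of $M_1$ and whose matrix has norm at most $\epsilon$.
\end{lem}

\begin{proof}
Let $s$ be the rank of $M_1$, and let $y=\sum y_Ie_I$ span $\wedge^sM_1\subset\wedge^sM$. After scaling $y$ and reordering the frame, $|y_I|\leq1$ for all $I$ and $y_{\{1,\ldots,s\}}=1$. We have $\nabla y=\omega\otimes y$ for some $1$-form $\omega$. The $\{1,\ldots,s\}$ component of this equation gives $|\omega|\leq\epsilon$. The other components then give $|\dd y_I|\leq\epsilon$.

Now $M_1$ has a frame $e_a+\sum_{b>s}f_{ab}e_b$, $1\leq a\leq s$, where each $f_{ab}$ is one of the $\pm y_I$. Complete it by $e_{s+1},\ldots,e_r$ and use (\ref{gauge}).
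\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We first work over a $p$-adic function field $F$, by induction on $r$. Let $M$ be the module defined by $\theta$.

\medskip\noindent
1.\ By Proposition \ref{formal} we may replace $F$ by any finite extension, and we may assume $M$ is irreducible over all of them.

The constants of $F$ are algebraically closed, so $M$ has a differential Galois group $G$ over $C$. We use two standard facts (\cite{PS} Chapters 1--2 and Appendix D). The tensor category generated by $M$ is the category of representations of $G$. A finite extension of $F$ replaces $G$ by a closed subgroup of finite index, and a suitable one replaces it by its identity component. So we may assume $G$ is connected. Having done this, we choose coordinates of $F$.

The group $G$ has a faithful irreducible representation. Hence it is reductive and its center $Z$ acts by scalars. Write $\opn{Lie}(G/Z)=\bigoplus\mfrak{g}_a$ with simple ideals $\mfrak{g}_a$, and let $V_a$ be the module corresponding to the representation $\mfrak{g}_a$. It is irreducible over every finite extension of $F$. The adjoint action embeds $V_a$ in $\opn{End}V_a$, so
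\[ R_i(V_a)\geq R_i(\opn{End}V_a)\quad\text{for all }i. \]
By part 1 of Proposition \ref{spectral}, this forces $V_a$ to be convergent.

The representation $\bigoplus\mfrak{g}_a$ of $G/Z$ is faithful. Therefore every representation of $G/Z$ corresponds to a convergent module. This applies to $M^{\otimes r}\otimes(\det M)^\vee$. By Proposition \ref{formal} and Lemma \ref{convergent},
\[ r^r\,w_m(M)=w_m\bigl(M^{\otimes r}\otimes(\det M)^\vee\bigr)=0. \]

\medskip\noindent
2.\ Assume $p>r$. Suppose $M$ becomes reducible over an unramified extension $F_1$ of degree dividing $r!$. By Lemma \ref{submodule}, Proposition \ref{frames} and induction, $T_m(\theta)=\dd\beta_1$ over $F_1$ with $|\beta_1|\leq|\theta|^{2m-2}$. Take $\beta=[F_1:F]^{-1}\opn{Tr}_{F_1/F}\beta_1$. It obeys the same bound because the degree is prime to $p$.

Otherwise replace $\theta$ by $\theta-r^{-1}(\tr\theta)\cdot1$. This is a twist by a module of rank $1$. It preserves $T_m(\theta)$ and the irreducibility, and it does not increase $|\theta|$. Now $\det M$ is trivial, so $M$ is convergent by part 2 of Proposition \ref{spectral}. Apply Lemma \ref{convergent}.

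\medskip
It remains to descend to $K_v$. Let $\hat k$ be the completion of $k$, let $\bar k$ be an algebraic closure of $\hat k$, and let $C$ be its completion. Since $\hat k$ is discretely valued, there is a $\hat k$-linear projection $\pi:C\to\hat k$ of norm $1$. Every element of $\bar k(t)$ is a fraction $P/Q$ with $Q\in\hat k[t]$. The rule $P/Q\mapsto\pi(P)/Q$ does not increase norms. So it extends to a $K_0$-linear projection $\pi:F_0\to K_0$ from the Gauss field over $C$, which commutes with the $\partial_i$.

The ring $K_v\otimes_{K_0}F_0$ is a finite product of $p$-adic function fields. So $T_m(\theta)$ has a primitive over it, and $1\otimes\pi$ carries this to a primitive over $K_v$. If $K_v/K_0$ is unramified, the $t_i$ are coordinates of each factor, and the product of the valuation rings of the factors is $\mcal{O}_{K_v}\otimes_{\mcal{O}_{K_0}}\mcal{O}_{F_0}$. Then $1\otimes\pi$ does not increase norms either.
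\end{proof}

\section{Divisibility}

Let $B$ be a smooth $\mbb{Z}$-algebra and $R$ a smooth $B$-algebra. For instance $B$ can be the ring of integers of a number field with the discriminant inverted.

\begin{thm}\label{thmC}
Let $\theta\in\mrm{M}_r(\Omega^1_{R/B})$ be integrable, and let $w\in\mrm{H}^{2m-1}(\Omega^{\bdot}_{R/B})$ be the class of $T_m(\theta)$.
\begin{enumerate}
\item $w$ is divisible by every integer prime to $r!$.
\item There is an integer $c\geq1$, with no prime factor larger than $r$, such that $cw$ is divisible by every positive integer.
\end{enumerate}
\end{thm}

The passage from the places to all of $\opn{Spec}R$ uses a higher form of the Cartier isomorphism.

\begin{lem}\label{inject}
Let $q=p^e$, and let $\mfrak{p}$ run over the minimal primes of $R$ containing $p$. Then the map
\[ \mrm{H}^j(\Omega^{\bdot}_{R/B}/q)\to\prod\nolimits_{\mfrak{p}}\mrm{H}^j(\Omega^{\bdot}_{R_{\mfrak{p}}/B}/q) \]
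is injective.
\end{lem}

\begin{proof}
Write $\bar B=B/q$ and $\bar R=R/q$. The differential is linear over the subring generated by the $q$-th powers, and $\bar R$ is integral over this subring. So the assertion is local on $\opn{Spec}\bar R$, and we may assume $\bar R$ is \'etale over $\bar B[t]=\bar B[t_1,\ldots,t_n]$.

The inclusion $\bar B[t^q]\subset\bar B[t]$ is a universal homeomorphism on spectra. Hence $\bar R=R'\otimes_{\bar B[t^q]}\bar B[t]$ for an \'etale $\bar B[t^q]$-algebra $R'$, and $\dd$ kills $R'$. Let $P^{\bdot}$ be the complex of free $\mbb{Z}/q$-modules spanned by the forms $t^I\dd t_J$ with all exponents less than $q$. Then
\[ \Omega^{\bdot}_{\bar R/\bar B}=R'\otimes_{\mbb{Z}/q}P^{\bdot}. \]
Since $R'$ is flat over $\mbb{Z}/q$, the cohomology is a direct sum of modules $R'/p^a$. Each of these is an iterated extension of copies of the reduced ring $R'/p$. So it injects into the product of its localizations at the minimal primes.
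\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Fix $p$. For each $\mfrak{p}$ as in the lemma, $R_{\mfrak{p}}$ and $B_{\mfrak{p}\cap B}$ are discrete valuation rings with uniformizer $p$. \'Etale coordinates at $\mfrak{p}$ show that they define a smooth $p$-adic place of the extension of fraction fields. The forms of norm at most $1$ are those in the $p$-adic completion of $\Omega^{\bdot}_{R_{\mfrak{p}}/B}$.

By Theorem \ref{thmB} there is a power $c_p$ of $p$ such that $c_pT_m(\theta)$ has a primitive of norm at most $1$ at each of these finitely many places. For $p>r$ we can take $c_p=1$. By Lemma \ref{inject}, for every $e$ we can write
\[ c_pT_m(\theta)=\dd\beta+p^e\gamma \]
with $\beta,\gamma\in\Omega^{\bdot}_{R/B}$. The form $\gamma$ is closed, since the complex is torsion free. So $c_pw$ is divisible by all powers of $p$. Take $c=\prod_{p\leq r}c_p$.
\end{proof}

\begin{exa}
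Integrability is needed. Let $Y$ be the cube of an elliptic curve over $\mbb{Q}$, with invariant forms $\omega_1,\omega_2,\omega_3$. Let $\theta=\sum x_i\omega_i$ for a basis $(x_i)$ of $\mfrak{sl}_2$. The Chern-Simons form $\tr(\theta\,\dd\theta-\frac23\theta^3)$ is closed, and it is a nonzero multiple of $\omega_1\wedge\omega_2\wedge\omega_3$. At a large prime of ordinary reduction the Cartier operator does not kill it. So it is not exact modulo $p$, even at the generic point.
\end{exa}

\begin{exa}
A divisible class need not be zero. Let $R$ be the coordinate ring of $\mrm{SL}_2$ over $\mbb{Z}[1/2]$, and $\theta=\dd g\cdot g^{-1}$. The class of $T_2(\theta)$ is divisible, and it spans $\mrm{H}^3_{\mrm{DR}}(\mrm{SL}_2/\mbb{Q})$. It dies on the big cell, by Lemma \ref{elementary}.
\end{exa}

\begin{question}\label{hasse}
Let $R$ be a domain. Does every divisible class in $\mrm{H}^j(\Omega^{\bdot}_{R/B})$ vanish at the generic point of $\opn{Spec}R$?
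\end{question}

For $j=1$ the answer is yes, by the solvable case of the Grothendieck-Katz conjecture (cf.\ \cite{Bo}). By Theorem \ref{thmC}, a positive answer for $j=2m-1$ would imply $w_m=0$ for all integrable connections, algebraic or adelic.

\section{Variations of Hodge Structure}

In this section $X$ is a smooth projective variety over $\mbb{C}$. Every representation of $\pi_1(X)$ can be deformed to one underlying a complex variation of Hodge structure (\cite{Si1} Theorem 3).

\begin{thm}\label{thmD}
Suppose $(\mcal{E},\nabla)$ deforms to a complex variation of Hodge structure with Hodge numbers $h^a$, $a\in\mbb{Z}$. Let $h:=\max_a(h^a+h^{a+1})$. Then $w_m(\mcal{E},\nabla)=0$ for all $m>h$.
\end{thm}

In particular the top class $w_r$ vanishes unless the Hodge numbers are concentrated in two adjacent degrees.

\begin{proof}
By \cite{BE1} Theorem 5.6.2 (cf.\ \cite{Es} Theorem 2.2), it suffices to show that $c_m(\mcal{E})\in\mrm{CH}^m(X)_{\mbb{Q}}$ is represented by a cycle homologous to zero on a divisor. Deformation changes $c_m(\mcal{E})$ by an algebraically trivial cycle, since the De Rham representation scheme carries a universal bundle \cite{Si2}. As $m\geq2$, such a cycle is homologous to zero on a divisor. So we may assume that $\mcal{E}$ itself is a variation, with Hodge filtration $\mcal{F}^a$ and graded pieces $\mcal{E}^a$.

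First we show that
\begin{equation}\label{griffiths}
c_j(\mcal{F}^a)=0\ \text{ in }\mrm{H}^{2j}(X,\mbb{Q})\quad\text{for }j>h^a.
\end{equation}
Let $\phi$ be the Higgs field and $\phi^*$ its adjoint. The curvature of the Hodge metric on $\mcal{E}^a$ is $A_a+B_a$, where $A_a=-\phi^*\phi$ and $B_a=-\phi\phi^*$. Since $\phi\wedge\phi=0$ and $\phi^*\wedge\phi^*=0$, we have $A_aB_a=B_aA_a=0$. A cyclic permutation gives $\tr B_a^j=-\tr A_{a+1}^j$. Hence
\[ \sum\nolimits_{b\geq a}\tr(A_b+B_b)^j=\tr A_a^j\qquad(j\geq1). \]
So the Chern classes of $\mcal{F}^a$ are represented, up to constants, by the elementary invariant polynomials of the $h^a\times h^a$ matrix $A_a$. This proves (\ref{griffiths}).

Let $I\subset\mrm{CH}^{\bdot}(X)_{\mbb{Q}}$ be the ideal generated by the homologically trivial classes of codimension at most $h$. We claim that $c_j(\mcal{F}^a)\in I$ for $j>h^a$, and argue by descending induction on $a$. For $j\leq h^a+h^{a+1}$ the claim follows from (\ref{griffiths}). For larger $j$ it follows from the induction hypothesis and the formula
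\[ c_j(\mcal{F}^a)=\sum\nolimits_{l\leq h^a}c_l(\mcal{E}^a)\,c_{j-l}(\mcal{F}^{a+1}). \]

Take $a$ so small that $\mcal{F}^a=\mcal{E}$ and $h^a=0$. We get $c_m(\mcal{E})\in I$. As $m>h$, this class is a sum of products $[Z]\cdot y$, where $Z\subsetneq X$ is a subvariety and $y$ is homologically trivial. If $\iota:\tilde Z\to X$ is a resolution of $Z$, then $[Z]\cdot y=\iota_*\iota^*y$. This cycle is homologous to zero on $Z$, hence on any divisor containing $Z$.
\end{proof}

\appendix
\section{Coordinates and Frobenius Antecedents}

The facts proved here are standard. We give the arguments because the usual references work in somewhat different settings. The notation is that of Section 3.

\begin{lem}\label{fields}
Let $F$ be a $p$-adic function field.
\begin{enumerate}
\item $F$ has coordinates, and they give the same complex $\Omega^{\bdot}_F$ as the original variables.
\item The field of constants of $F$ is $C$.
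\end{enumerate}
\end{lem}

\begin{proof}
1.\ By Krasner's Lemma, $F$ is the completion of a finite extension $K$ of $C(t)$. Thus $\Omega^{\bdot}_F=F\otimes_K\Omega^{\bdot}_{K/C}$, with $\dd$ extended by continuity. Choose $t_1',\ldots,t_n'\in K$ lifting a separating transcendence basis of $\tilde F/\tilde C$. Then $F$ is finite over the Gauss field $F_0'$ in these variables, with separable residue extension and the same value group. By the stability theorem of Grauert-Remmert (\cite{BGR} \S5.3.2 and \S3.6.2) there is no defect. So $F/F_0'$ is unramified.

\medskip\noindent
2.\ The minimal polynomial of a constant has constant coefficients, so we may assume $F$ is a Gauss field. Suppose $f\notin C$ is a constant. Choose polynomials $P,Q$ with $|Q|=1$, such that $|f-P/Q|$ is less than the distance from $f$ to $C$. Pick a monomial whose coefficient in $Q$ is a unit. After adding an element of $C$ to $f$ and scaling, we may assume that this monomial does not occur in $P$ and that $|P|=1$.

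Then $|f|=1$, and the residue $\tilde f=\tilde P/\tilde Q$ does not lie in $\tilde C$. But $\tilde f$ is killed by all the divided derivatives $\partial_i^j/j!$ with $j\geq1$, which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{antecedent}]
Let $D:=t_i\nabla_i$. For $u\in C$ with $|u-1|<R_i(M)$ define an operator on $M$ by
\[ \tau_u:=\sum_{j\geq0}(u-1)^j\,t_i^j\,\nabla_i^j/j!=\sum_{j\geq0}(u-1)^j\binom{D}{j}. \]
These operators satisfy $\tau_u\tau_{u'}=\tau_{uu'}$, and they are compatible with tensor operations. They commute with $D$ and with the $\nabla_j$ for $j\neq i$. For $M=F$ they are field automorphisms, trivial on $\tilde F$, with $\tau_u(t_i)=ut_i$. In general they are semilinear.

Let $F'$ be the fixed field of the group $\mu_p$. It contains the Gauss field $F_0'$ in $t_1,\ldots,t_i^p,\ldots,t_n$, and $[F':F_0']=[F:F_0]$. The norm to $F'$ of $f\in\mcal{O}$ has residue $\tilde f^p$, so $\tilde F/\tilde F'$ is purely inseparable. Hence the separable degree of $\tilde F'/\tilde F_0'$ is $[F:F_0]$, and $F'/F_0'$ is unramified.

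Now assume $R_i(M)>\rho_0$. Since $|\zeta-1|\leq\rho_0$ for $\zeta\in\mu_p$, this group acts on $M$. Let $M'$ be the space of invariants. By Galois descent $M=F\otimes_{F'}M'$. We make $M'$ a module over $F'$ by letting $t_i^p\,\partial/\partial(t_i^p)$ act as $D/p$. The radii $R_j$ with $j\neq i$ can be computed on a frame of $M'$, so they do not change.

Let $s\in|C^\times|$ with $\rho_0<s<1$. The disc $|u-1|\leq s$ is the preimage of the disc $|u'-1|\leq s^p$ under $u\mapsto u^p$. Its ring of functions is free over that of the second disc, with basis $1,u,\ldots,u^{p-1}$. Take $x\in M'$. If $s<R_i(M)$, then $u\mapsto\tau_ux$ is a $\mu_p$-invariant analytic function on the first disc. So it is an analytic function of $u'=u^p$ on the second, with Taylor series
\[ \sum_{j\geq0}(u'-1)^j\binom{D/p}{j}x . \]
Conversely, if this series converges on the second disc, then $\tau_ux$ converges on the first. Therefore $R_i(M')=R_i(M)^p$.
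\end{proof}

\begin{thebibliography}{CGG}

\bibitem[BE1]{BE1} S.\ Bloch and H.\ Esnault, Algebraic Chern-Simons theory, Amer.\ J.\ Math.\ \textbf{119} (1997), 903--952.

\bibitem[BE2]{BE2} S.\ Bloch and H.\ Esnault, A Riemann-Roch theorem for flat bundles, with values in the algebraic Chern-Simons theory, Ann.\ of Math.\ \textbf{151} (2000), 1025--1070.

\bibitem[BGR]{BGR} S.\ Bosch, U.\ G\"untzer and R.\ Remmert, ``Non-Archimedean Analysis,'' Springer, 1984.

\bibitem[Bh]{Bh} B.\ Bhatt, Crystals and Chern classes, arXiv:2310.00676.

\bibitem[BMR]{BMR} R.\ Bezrukavnikov, I.\ Mirkovi\'c and D.\ Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, Ann.\ of Math.\ \textbf{167} (2008), 945--991.

\bibitem[BO]{BO} S.\ Bloch and A.\ Ogus, Gersten's conjecture and the homology of schemes, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{7} (1974), 181--201.

\bibitem[Bo]{Bo} J.-B.\ Bost, Algebraic leaves of algebraic foliations over number fields, Publ.\ Math.\ IHES \textbf{93} (2001), 161--221.

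\bibitem[CD]{CD} G.\ Christol and B.\ Dwork, Modules diff\'erentiels sur des couronnes, Ann.\ Inst.\ Fourier \textbf{44} (1994), 663--701.

\bibitem[CDA]{CDA} D.\ Caro and M.\ D'Addezio, Injectivity failure in crystalline comparisons, arXiv:2511.11444.

\bibitem[CGG]{CGG} J.\ Carlson, M.\ Green and P.\ Griffiths, Variations of Hodge structure considered as an exterior differential system: old and new results, SIGMA \textbf{5} (2009), 087.

\bibitem[EH]{EH} H.\ Esnault and M.\ Harris, Chern classes of automorphic vector bundles, arXiv:1701.09073.

\bibitem[Es]{Es} H.\ Esnault, Characteristic classes of flat bundles and determinant of the Gauss-Manin connection, Proc.\ ICM Beijing 2002, arXiv:math/0206139.

\bibitem[ES]{ES} H.\ Esnault and A.\ Shiho, Chern classes of crystals, arXiv:1511.06874.

\bibitem[EV]{EV} H.\ Esnault and E.\ Viehweg, Chern classes of Gauss-Manin bundles of weight 1 vanish, $K$-Theory \textbf{26} (2002), 287--305.

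\bibitem[HY]{HY} R.\ H\"ubl and A.\ Yekutieli, Adelic Chern forms and applications, Amer.\ J.\ Math.\ \textbf{121} (1999), 797--839.

\bibitem[IS]{IS} J.\ Iyer and C.\ Simpson, Torsion of extended Chern-Simons classes for canonical extensions of flat bundles, arXiv:2608.20877.

\bibitem[Ka]{Ka} N.\ Katz, Nilpotent connections and the monodromy theorem, Publ.\ Math.\ IHES \textbf{39} (1970), 175--232.

\bibitem[Ke]{Ke} K.\ Kedlaya, Local and global structure of connections on nonarchimedean curves, Compos.\ Math.\ \textbf{151} (2015), 1096--1156.

\bibitem[KX]{KX} K.\ Kedlaya and L.\ Xiao, Differential modules on $p$-adic polyannuli, J.\ Inst.\ Math.\ Jussieu \textbf{9} (2010), 155--201; numbering as in arXiv:0804.1495.

\bibitem[PS]{PS} M.\ van der Put and M.\ Singer, ``Galois Theory of Linear Differential Equations,'' Springer, 2003.

\bibitem[Re]{Re} A.\ Reznikov, All regulators of flat bundles are torsion, Ann.\ of Math.\ \textbf{141} (1995), 373--386.

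\bibitem[Si1]{Si1} C.\ Simpson, Higgs bundles and local systems, Publ.\ Math.\ IHES \textbf{75} (1992), 5--95.

\bibitem[Si2]{Si2} C.\ Simpson, Moduli of representations of the fundamental group of a smooth projective variety II, Publ.\ Math.\ IHES \textbf{80} (1994), 5--79.

\bibitem[Xi]{Xi} L.\ Xiao, On the refined ramification filtrations in the equal characteristic case, Algebra Number Theory \textbf{6} (2012), 1579--1667.

\end{thebibliography}

\end{document}
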